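\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title{On the singular boundary of a charged black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
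We consider spherically symmetric solutions of the Einstein-Maxwell-scalar
field equations, with nonzero charge and with initial data of any size.
We give a necessary and sufficient condition, involving the mass along a
single curve, for the singularity to be of Kasner type near a spacelike point.
Using a monotonic energy, we show that Kasner regions are present whenever
the limiting flux of the scalar field is nonzero. We deduce that for generic
smooth initial data, the Kasner points are open and dense in the spacelike
part of the singularity.
\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

A charged spherically symmetric black hole can end in a Cauchy horizon, or in
a singular boundary on which the area radius $r$ vanishes. For the
Einstein-Maxwell-scalar field equations, much is known about the Cauchy horizon
\cite{Dafermos03,LukOh}. The singular boundary can be empty \cite{Dafermos14}.
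Our subject is its geometry when it is not.

The expected picture goes back to Belinski and Khalatnikov \cite{BK}.
Near a typical point of the singular boundary, the solution should resemble a
Kasner solution, with scalar field $\phi \approx \alpha \log (1/r)$. If
$0 < \alpha^2 < 1$ then the electric field grows and causes a bounce to the
parameter $1/\alpha$. Hence the final state should have $\alpha^2 > 1$. The
problem is to prove this for generic data, without assuming that the solution
ever comes close to a homogeneous one.

When the charge vanishes there are no bounces, and there are results for large
data \cite{AnZhang,Christodoulou,Li23}. With charge, the results known to me
begin with some control near the singularity. Li derived Kasner asymptotics
from a subcriticality hypothesis on the electric field \cite{Li23}. In
\cite{Li24}, which is the closest earlier work, he justified the bounce for an
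open class of inhomogeneous data whose spatial derivatives are controlled at
the outset. Van de Moortel analyzed spacelike singularities that meet a Cauchy
horizon \cite{VdM}. Without symmetry, there are stability theorems near Kasner
solutions \cite{AHS,FRS}. The model for a theorem about generic large data is
Ringstr\"om's work on Gowdy spacetimes \cite{Ringstrom06,Ringstrom09}. There the
area of the orbits solves a free wave equation. Here its equation has a source
term, which need not be small.

We write the metric as
\begin{equation}
g = - \Omega^2 \, du \, dv + r^2 g_{S^2}, \qquad u = t-x, \quad v = t+x.
\end{equation}
The scalar field is real and massless, and the charge $Q \neq 0$ is a fixed
constant. Smooth initial data are given at $t=0$, for $x$ in an open interval
$J$. The quotient of the maximal future development is
$M = \{0 \le t < t_{\max}(x)\}$, where $t_{\max}$ is $1$-Lipschitz or
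identically infinite. Let $\cB$ be the part of the graph of $t_{\max}$ that
lies in the interior of the domain of dependence of $J$, in the $(t,x)$-plane.
This leaves out null infinity and the Cauchy horizons that issue from timelike
infinity. The {\em singular boundary} $\cS$ is the set of points of $\cB$ at
which $r$ tends to zero. For the asymptotically flat data considered in
\cite{Dafermos14,Kommemi}, it is all of $\cB$. A point of $\cS$ is
{\em spacelike} if it lies on no null segment of $\cB$. A {\em gradient line}
is an integral curve of $\nabla r$.

\begin{definition} \label{def:kasner}
A point $p \in \cS$ is a Kasner point if the following hold. There is a smooth
spacelike arc of $\cB$ around $p$, with coordinate $\theta$, each point of
which is the endpoint of one gradient line. These lines fill the part of $M$
near $p$. In the resulting coordinates $(r, \theta)$,
\begin{equation} \label{kasner}
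g = - e^{2A} r^{\alpha^2+1} dr^2 + e^{2B} r^{\alpha^2-1} d\theta^2 + r^2 g_{S^2},
\qquad \phi = \alpha \log (1/r) + C.
\end{equation}
Here $\alpha = \alpha(\theta)$ is smooth and $\alpha^2 > 1$. For some
$\sigma > 0$, the functions $A$, $B$ and $C$ converge as $r \rightarrow 0$,
along with all of their $\theta$-derivatives, at the rate $O(r^\sigma)$.
\end{definition}

The Kasner points form an open subset of $\cS$. The Kasner exponents of
(\ref{kasner}) are $\frac{\alpha^2-1}{\alpha^2+3}$, $\frac{2}{\alpha^2+3}$ and
$\frac{2}{\alpha^2+3}$, all of which are positive. The scalar curvature blows up
like $r^{-\alpha^2-3}$.

Call a topological space $\cX$ of initial data on $J$ {\em admissible} if
\begin{enumerate}
\item $\cX$ is a Baire space whose topology is at least as fine as the
$C^\infty_{loc}$-topology, and
\item Whenever initial data $d_j$ agree with $d \in \cX$ outside of a fixed
compact set, and converge smoothly to $d$, they eventually lie in $\cX$ and
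converge to $d$ in $\cX$.
\end{enumerate}
One example is the space of all data, with the $C^\infty_{loc}$-topology.
Another is the space of data whose difference from a given asymptotically flat
data set lies in a weighted $C^\infty$-space. Both are closed subsets of
Fr\'echet spaces, once we use $\log r$ and $\log \Omega$ as variables. Open
subsets of admissible spaces are admissible. The main result is the following.

\begin{theorem} \label{thm:generic}
Let $\cX$ be admissible. For a residual set of initial data in $\cX$, every
spacelike point of $\cS$ is a limit of Kasner points.
\end{theorem}

Thus for generic data, $\cS$ is covered by the closure of the Kasner set and
countably many null segments. There is an open set of data for which not every
point is a Kasner point (Example \ref{ex:spike}). We do not prove that the
exceptional set has measure zero, and we do not rule out the null segments.

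Theorem \ref{thm:generic} rests on two results that hold for all data. Let
\begin{equation}
\varpi = \frac{r}{2} \left( 1 - g(\nabla r, \nabla r) \right) + \frac{Q^2}{2r}
\end{equation}
be the renormalized Hawking mass. In the trapped region, $\varpi > Q^2/(2r)$.
The next theorem says that a slight improvement of this inequality, along one
curve, determines the geometry of a neighborhood.

\begin{theorem} \label{thm:mass}
Suppose that a gradient line ends at a spacelike point $p \in \cS$. Then $p$ is
a Kasner point if and only if, along the line,
\begin{equation} \label{masscond}
\int_0 \frac{dr}{r^2 \varpi} < \infty.
\end{equation}
\end{theorem}

It remains to find such curves. Let $\Sigma \subset M$ be a compact arc on
which $r$ is constant and $r_u, r_v < 0$. From its endpoints, follow the two
future null rays that head toward each other. Let $n$ be the future unit normal
to the level sets of $r$.

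\begin{theorem} \label{thm:flux}
There is some $r_* > 0$, depending only on $Q$, with the following property.
Suppose that $r \le r_*$ on $\Sigma$ and that the two rays do not meet in $M$.
Then the flux $\int n(\phi) \, \dvol$, through the part of $\{r = \rho\}$
between the rays, has a limit as $\rho \rightarrow 0$. If the limit is nonzero
then there is an arc of Kasner points between the rays.
\end{theorem}

The starting point is a paper of Lott \cite{Lott}. For $T^2$-symmetric vacuum
spacetimes, he multiplied the usual energy by a power of the orbit area and
added a holonomy term, to get a quantity that decreases toward the singularity
\cite[Section 2.3]{Lott}. For CMC foliations with nonpositive scalar curvature,
he normalized the volume form so that it has a limit at the singularity, and
found Kasner-like behavior in an integral sense with respect to the limit
\cite[Section 3.1]{Lott}. His limiting measure could be zero. We combine the two
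ideas. In our setting the analog of the holonomy term is itself a normalized
volume, and the energy bounds the square of the flux by a multiple of this
volume. Hence a nonzero limiting flux makes the limiting measure nonzero.
We then show that each point of positive density is a Kasner point. Finally, we
change the flux by perturbing the solution in a region that neither of the two
rays can see.

The proofs also apply to plane and hyperbolic symmetry, to a nonzero
cosmological constant, and to polarized $T^2$-symmetric vacuum spacetimes with
twist; see Example \ref{ex:models}. In the last case, Kasner asymptotics were
known for families of solutions \cite{IK} and for data near certain Kasner
solutions \cite{ABIO}.

Section \ref{sect2} has the equations and the monotonic quantities. Theorems
\ref{thm:mass} and \ref{thm:flux} are proved in Section \ref{sect3}, and Theorem
\ref{thm:generic} in Section \ref{sect4}.

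\section{Monotonic quantities} \label{sect2}

Subsection \ref{subsect2.1} puts the equations in a scale-invariant form.
Subsection \ref{subsect2.2} describes the regions in which we work.
The energy and the limiting measure are in Subsection \ref{subsect2.3}.

\subsection{Geometric setup} \label{subsect2.1}

Put $R = r^2$ and $\omega = r \Omega^2$. With the normalization of
\cite{LukOh}, the field equations become the evolution equations
\begin{equation} \label{evol}
R_{uv} = \omega W(R), \qquad
(\log \omega)_{uv} = \omega W'(R) - 2 \phi_u \phi_v, \qquad
(R \phi_u)_v + (R \phi_v)_u = 0,
\end{equation}
and the constraints
\begin{equation} \label{constr}
(R_u/\omega)_u = - 2 R \phi_u^2/\omega, \qquad
(R_v/\omega)_v = - 2 R \phi_v^2/\omega,
\end{equation}
where $W(R) = \frac12 R^{-3/2}(Q^2 - R)$. The system (\ref{evol}) is
semilinear, and it propagates (\ref{constr}). We use its standard local
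theory: finite speed of propagation, Cauchy stability on compact sets, and an
existence time that only depends on the $C^1$-norm of
$(\log R, \log \omega, \phi)$.

The only property of $W$ that we need is that
\begin{equation} \label{Wform}
W(R) = R^{-1-2\gamma} W_0(R),
\end{equation}
where $\gamma > 0$, $W_0$ is smooth on $[0, \infty)$ and $W_0(0) > 0$. We also
allow $J$ to be a circle, in which case we pass to the universal cover.

\begin{example} \label{ex:models}
\begin{enumerate}
\item If the symmetry surfaces have curvature $k$ and there is a cosmological
constant $\Lambda$ then $W = \frac12 R^{-3/2}(Q^2 - kR + \Lambda R^2)$. Hence
$\gamma = \frac14$.
\item Consider a polarized $T^2$-symmetric vacuum metric with twist constant
$K \neq 0$, in the notation of \cite[Section 2.3]{Lott}. Write
$e^{2\eta}(-dR^2 + a^{-2} d\theta^2) = - \omega \, du \, dv$, with $R$
decreasing to the future, and put $\phi = U$. The equations in \cite{IW} become
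(\ref{evol})-(\ref{constr}) with $W = \frac18 K^2 R^{-3}$. Hence $\gamma = 1$.
\end{enumerate}
\end{example}

Put $\tau = - \log R$ and
\begin{equation}
\Gamma(\tau) = - \frac12 \left( 1 + \frac{R W'}{W} \right) = \gamma + O(e^{-\tau}).
\end{equation}
Fix $\tau_*$ so that $W > 0$ and $\Gamma \le 2 \gamma$ when $\tau \ge \tau_*$.
In a region where $\tau \ge \tau_*$, and where $\lambda = - R_v$ and
$\nu = - R_u$ are positive, put
\begin{equation}
e_+ = \frac{R}{\lambda} \partial_v, \qquad e_- = \frac{R}{\nu} \partial_u, \qquad
T = \frac{e_+ + e_-}{2}, \qquad D = \frac{e_+ - e_-}{2}.
\end{equation}
Then $e_\pm \tau = T \tau = 1$ and $D \tau = 0$. The integral curves of $T$ are
the gradient lines. The scale-invariant variables are
\begin{equation}
X = e_+ \phi, \quad Y = e_- \phi, \quad w = T\phi = \frac{X+Y}{2}, \quad
z = D\phi = \frac{X-Y}{2}, \quad N = \frac{R \omega W}{2 \lambda \nu}.
\end{equation}
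The positive function $N$ measures the strength of the electric field.

The first equation in (\ref{evol}) gives
\begin{equation} \label{lambdaeq}
e_- \log \lambda = e_+ \log \nu = - 2N, \qquad [T, D] = (2N-1) D.
\end{equation}
The third one says that $e_-(\lambda X) = \frac12 \lambda (Y-X)$ and
$e_+(\nu Y) = \frac12 \nu (X-Y)$, so
\begin{equation} \label{XY}
e_- X = 2NX + \tfrac12 (Y-X), \qquad e_+ Y = 2NY + \tfrac12 (X-Y).
\end{equation}
The constraints say that $e_+ \log (\lambda/\omega) = 2X^2$ and
$e_- \log (\nu/\omega) = 2Y^2$. Given (\ref{lambdaeq}), they are equivalent to
\begin{equation} \label{Nnull}
e_+ \log N = 2(\Gamma + N - X^2), \qquad e_- \log N = 2(\Gamma + N - Y^2).
\end{equation}
Taking sums and differences,
\begin{align} \label{wz}
Tw & = Dz + 2Nw, & Tz & = Dw + (2N-1) z, \\
T \log N & = 2(\Gamma + N - w^2 - z^2), & D \log N & = - 4wz. \notag
\end{align}

\begin{example}
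Suppose that $\Gamma = \gamma$, $z = 0$ and $w > 0$. Then
$(\gamma + N + w^2)/w$ is constant along a gradient line, so
$N = (w - w_-)(w_+ - w)$ with $w_- w_+ = \gamma$. This is the bounce from $w_-$
to $w_+$. It becomes arbitrarily violent as $w_- \rightarrow 0$.
\end{example}

The next lemma is a form of the monotonicity of the Hawking mass. No bound on
the scalar field enters into it.

\begin{lemma} \label{lem:harnack}
Suppose that a future causal curve in the region goes from $q$ to $q'$, with
$\tau(q') - \tau(q) \le \ell$. If $N(q) \le \gamma e^{-4 \gamma \ell}$ then
$N(q') \le 2 e^{4 \gamma \ell} N(q)$.
\end{lemma}
\begin{proof}
By (\ref{Nnull}), $e_\pm (1/N) \ge - 4\gamma/N - 2$. Hence
$e^{4 \gamma \tau} \left( \frac{1}{N} + \frac{1}{2\gamma} \right)$ is
nondecreasing along future causal curves. It follows that
\[
\frac{1}{N(q')} \ge \frac{e^{-4\gamma \ell}}{N(q)} - \frac{1}{2\gamma}
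\ge \frac{e^{-4\gamma \ell}}{2N(q)}. \qedhere
\]
\end{proof}

\subsection{Level arcs} \label{subsect2.2}

A {\em level arc} is a compact arc $\Sigma \subset M \cap \{t > 0\}$ on which
$\tau$ is a constant $\tau_0 \ge \tau_*$ and $\lambda, \nu > 0$. It is
spacelike. Let $u_1$ be the value of $u$ at its left end and let $v_2$ be the
value of $v$ at its right end. Let $\Delta$ be the closed region in the plane
that is bounded by $\Sigma$ and the two {\em sides} $u = u_1$ and $v = v_2$.
Put $\cD = \Delta \cap M$. We say that $\Sigma$ is {\em singular} if the vertex
$(u_1, v_2)$ is not in $M$.

The following is a simple case of the extension principle of \cite{Kommemi}.

\begin{lemma} \label{lem:cont}
We have $\lambda, \nu > 0$ on $\cD$. For each $s$, the set
$\cD \cap \{\tau \le s\}$ is compact.
\end{lemma}
\begin{proof}
By (\ref{constr}), $\lambda/\omega$ is nondecreasing in $v$ and $\nu/\omega$ is
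nondecreasing in $u$. Hence $\lambda, \nu > 0$, so $\tau \ge \tau_0$ and
$W > 0$. Then $\lambda_u = \nu_v = - \omega W < 0$. Thus $\lambda$, $\nu$ and
$\omega = (\omega/\lambda) \lambda$ are bounded above on $\cD$.

Suppose that $q \notin M$ is a limit of points in $\cD \cap \{\tau \le s\}$.
Then $\tau \le s$ on $I^-(q) \cap \Delta$. Replacing $q$ by a lowest point of
$(J^-(q) \cap \Delta) - M$, we can assume that the rest of $J^-(q) \cap \Delta$
lies in $M$. On this set, the equation
$2R \phi_{uv} = \nu \phi_v + \lambda \phi_u$ has bounded coefficients, so
Gronwall's inequality bounds $\phi$ in $C^1$. Then (\ref{evol}) bounds
$\log \omega$ in $C^1$. The local existence theorem, applied just below $q$,
gives $q \in M$. This is a contradiction.
\end{proof}

Each point of $\cD$ can be followed backward along $T$ to $\Sigma$. Hence a
coordinate $\theta$ on $\Sigma$, increasing to the right, gives coordinates
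$(\tau, \theta)$ on $\cD$ with $T = \partial_\tau$ and $D = E \partial_\theta$,
for some $E > 0$. Put $m = R/E$. From the definitions and (\ref{lambdaeq}),
\begin{equation} \label{meq}
v_\theta = \frac{m}{2\lambda}, \qquad u_\theta = - \frac{m}{2\nu}, \qquad
m_\tau = - 2Nm.
\end{equation}
We normalize $\theta$ so that $m = 1$ on $\Sigma$. Then
\begin{equation} \label{Elower}
m \le 1, \qquad E \ge e^{-\tau}.
\end{equation}
In the spherically symmetric case, one finds
\begin{equation} \label{metric}
g = \frac{N}{Q^2 - r^2} \left( - 4r^2 dr^2 + m^2 d\theta^2 \right) + r^2 g_{S^2},
\qquad N = \frac{Q^2 - r^2}{4 r^2 |g(\nabla r, \nabla r)|}.
\end{equation}

The sides are graphs $\theta = \theta_\pm(\tau)$, with $\theta_\pm' = \mp E$.
Suppose that $\Sigma$ is singular. By Lemma \ref{lem:cont}, $\tau$ tends to
infinity along both sides, and a gradient line either hits a side or exists for
all $\tau$. Hence
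\begin{equation}
\cD = \{ (\tau, \theta) \, : \, \tau \ge \tau_0, \: \theta \in I_\tau \},
\qquad I_\tau = [\theta_-(\tau), \theta_+(\tau)].
\end{equation}
Write $\Sigma_\tau = \{\tau\} \times I_\tau$ and $I_\infty = \bigcap_\tau I_\tau$.

\begin{lemma} \label{lem:arc}
Let $p \in \cS$ be spacelike and let $I$ be an open interval that contains
$x(p)$. Then there is a singular level arc lying over $I$, whose sides leave $M$
at points $(u_1, v_1)$ and $(u_2, v_2)$ with
\begin{equation} \label{gap}
u_2 < u(p) < u_1, \qquad v_1 < v(p) < v_2.
\end{equation}
\end{lemma}
\begin{proof}
If $R_v \ge 0$ at $q \in M$ then by (\ref{constr}), $R_v \ge 0$ on the past ray
from $q$ along which $u$ is constant. Then $R(q)$ is at least the value of $R$
where the ray meets $\{t = 0\}$. This is impossible if $q$ is near $p$. Hence
$\lambda > 0$ near $p$, and similarly $\nu > 0$.

As $p$ is spacelike, all other points of $J^-(p) \cap \{t \ge 0\}$ lie in $M$.
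So for large $\tau_0$, the set $J^-(p) \cap \{\tau = \tau_0\}$ is a level arc
close to $p$, joining the two past null rays from $p$. Extend it slightly at
both ends. Then $u_1 > u(p)$ and $v_2 > v(p)$, so the arc is singular. No other
point of $\cB$ lies in $J^+(p)$, since $p$ is spacelike. Hence $v_1 < v(p)$ and
$u_2 < u(p)$.
\end{proof}

\subsection{Energy and flux} \label{subsect2.3}

Let $\Sigma$ be a singular level arc. Put
\begin{equation}
\cE(\tau) = \int_{I_\tau} (2\gamma + N + w^2 + z^2) \, m \, d\theta, \qquad
\cF(\tau) = \int_{I_\tau} w \, m \, d\theta.
\end{equation}
In the spherically symmetric case, $4 \pi m \, d\theta$ is the fiber integral of
$|\nabla \tau| \dvol$, and $4 \pi \cF$ is the flux in Theorem \ref{thm:flux}.

\begin{proposition} \label{prop:energy}
We have
\begin{align} \label{Eprime}
\frac{d\cE}{d\tau} = & - 2 \int_{I_\tau} \left( z^2 + (2\gamma - \Gamma) N \right)
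m \, d\theta \\
& - R (2\gamma + N + X^2) \big|_{\theta_-} - R (2\gamma + N + Y^2) \big|_{\theta_+}
\notag
\end{align}
and
\begin{equation} \label{Fprime}
\frac{d\cF}{d\tau} = - RX \big|_{\theta_-} - RY \big|_{\theta_+}.
\end{equation}
In particular, $\cE$ is monotonically nonincreasing in $\tau$.
\end{proposition}
\begin{proof}
From (\ref{wz}), $T(w^2 + z^2) = 2D(wz) + 4N(w^2+z^2) - 2z^2$. Using
(\ref{wz}), (\ref{meq}) and $mD = R \partial_\theta$, we obtain
\begin{align*}
\partial_\tau \left( (2\gamma + N + w^2 + z^2) m \right) & =
- 2 \left( z^2 + (2\gamma - \Gamma) N \right) m + 2 \partial_\theta (Rwz), \\
\partial_\tau (wm) & = \partial_\theta (Rz).
\end{align*}
Now integrate over $I_\tau$, using $m \theta_\pm' = \mp R$.
\end{proof}

\begin{remark}
In Example \ref{ex:models}(2), we have $m = a^{-1}$, and $\frac12 KH - m$ is
independent of time. So over a circle, and with $\gamma$ in place of $2\gamma$,
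the energy $\cE$ is the functional $\widetilde{\mathcal E}_K$ of \cite{Lott}, up
to an additive constant. The holonomy term there is the integral of $m$.
\end{remark}

For $\theta \in I_\infty$, equation (\ref{meq}) gives a limiting density
\begin{equation} \label{minfty}
m_\infty(\theta) = \lim_{\tau \rightarrow \infty} m(\tau, \theta) =
\exp \left( - 2 \int_{\tau_0}^\infty N(\tau, \theta) \, d\tau \right) \in [0,1].
\end{equation}

\begin{corollary} \label{cor:measure}
The limit $\cF_\infty = \lim_{\tau \rightarrow \infty} \cF(\tau)$ exists, and
\begin{equation} \label{lower}
\cF_\infty^2 \le \cE(\tau_0) \int_{I_\infty} m_\infty \, d\theta.
\end{equation}
\end{corollary}
\begin{proof}
By (\ref{Eprime}), $RX^2 |_{\theta_-}$ and $RY^2 |_{\theta_+}$ are integrable in
$\tau$. So is $R = e^{-\tau}$. By the Cauchy-Schwarz inequality, the right-hand
side of (\ref{Fprime}) is integrable. The same inequality gives
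$\cF(\tau)^2 \le \cE(\tau_0) \int_{I_\tau} m \, d\theta$. Equation (\ref{lower})
follows by dominated convergence.
\end{proof}

\section{Kasner regions} \label{sect3}

In Subsection \ref{subsect3.1} we estimate spatial derivatives when $N$ is
integrable. Subsection \ref{subsect3.2} gives an open condition, at a finite
time, that implies Kasner asymptotics. In Subsection \ref{subsect3.3} we verify
this condition at points where $m_\infty > 0$, and prove Theorems \ref{thm:mass}
and \ref{thm:flux}.

For general $W$, we define Kasner points as in Definition \ref{def:kasner},
with (\ref{kasner}) replaced by
\begin{align} \label{asympt}
\phi & = w_\infty \tau + \phi_\infty + O(e^{-\sigma \tau}), \qquad
\log m = \log m_\infty + O(e^{-\sigma \tau}), \\
\log N & = 2(\gamma - w_\infty^2) \tau + b_\infty + O(e^{-\sigma \tau}). \notag
\end{align}
Here $w_\infty$, $\phi_\infty$, $\log m_\infty$ and $b_\infty$ are smooth
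functions of $\theta$, with $w_\infty^2 > \gamma$, and the error bounds hold for
all $\theta$-derivatives. In the spherically symmetric case, (\ref{metric})
shows that this is the same as (\ref{kasner}), with $\alpha = 2 w_\infty$.

\subsection{Gradient estimate} \label{subsect3.1}

Consider a set $\cC = \{\tau \ge \tau_1, \, \theta \in B_\tau\} \subset \cD$,
where the $B_\tau$'s are compact intervals that vary continuously. Call $\cC$
{\em past-closed} if the backward integral curves of $e_+$, $e_-$ and $T$, from
any point of $\cC$, stay in $\cC$ until time $\tau_1$. For example, $\cD$ is
past-closed.

We use the following maximum principle, of a kind that is familiar from
\cite{IW,Ringstrom06}. Let $F(\tau)$ be the maximum over $B_\tau$ of finitely
many functions $|f_i|$, and suppose that it is attained by $f_i$ at $q$.
Following one of the three curves backward from $q$ shows that the upper left
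derivative $F'(\tau)$ is at most the derivative of $|f_i|$ along that curve.
There is a similar statement for minima.

\begin{lemma} \label{lem:grad}
Suppose that $\cC$ is past-closed and that
$\overline{N}(\tau) = \max_{B_\tau} N$ is integrable. Then $X$ and $Y$ are
bounded on $\cC$. For each $\epsilon > 0$, on $\cC$ we have
\begin{equation}
|z| + |DX| + |DY| = O \left( e^{-(1-\epsilon)\tau} \right).
\end{equation}
\end{lemma}
\begin{proof}
For $F = \max(|X|, |Y|)$, equation (\ref{XY}) gives $F' \le 2 \overline{N} F$.
Hence $X$ and $Y$ are bounded. Since $[e_\pm, D] = (2N-1)D$ and $DN = -4wzN$,
\begin{align*}
e_- DX & = (4N-1) DX + \tfrac12 (DY - DX) - 8wzNX, \\
e_+ DY & = (4N-1) DY + \tfrac12 (DX - DY) - 8wzNY.
\end{align*}
Now take $F = \max(|DX|, |DY|, \epsilon |z|)$. These equations, along with the
equation for $Tz$ in (\ref{wz}), give
$F' \le (-1 + \epsilon + C_\epsilon \overline{N}) F$. The lemma follows.
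\end{proof}

\subsection{Subcritical arcs} \label{subsect3.2}

The {\em horizon length} of a level arc is $\int d\theta/E$. It does not depend
on the choice of $\theta$.

\begin{definition}
A level arc at time $\tau_0$ is subcritical if its horizon length is greater
than four, and there is some $\delta > 0$ so that on the arc,
\begin{equation} \label{subcrit}
XY > 0, \qquad \min(X^2, Y^2) > \sup_{\tau \ge \tau_0} \Gamma + 2\delta, \qquad
N < \frac{\delta}{2}.
\end{equation}
\end{definition}

The next proposition is close to results in \cite{ABIO,Li23}. We give a proof
because we need the hypothesis in the form (\ref{subcrit}).

\begin{proposition} \label{prop:sub}
A subcritical arc is singular. A gradient line that starts on it, at horizon
distance at least two from both ends, ends at a Kasner point.
\end{proposition}
\begin{proof}
Changing the sign of $\phi$, we can assume that $X, Y > 0$ on $\Sigma$. By
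(\ref{XY}), the minimum of $\min(X,Y)$ over a level set in $\cD$ is
nondecreasing in $\tau$. Then (\ref{wz}) gives $N_\tau \le 2N(N - 2\delta)$, so
\begin{equation}
N \le \frac{\delta}{2} e^{-2\delta(\tau - \tau_0)}, \qquad m \ge e^{-1/2}, \qquad
E \le e^{1/2} e^{-\tau}
\end{equation}
on $\cD$. Hence each side moves by at most $e^{1/2} e^{-\tau_0} < 2 e^{-\tau_0}$
in $\theta$. As $E = e^{-\tau_0}$ on $\Sigma$, the sides do not meet, and the
gradient lines in question lie over the interior of $I_\infty$.

Put $a = - \log m$ and $b = \log N$, so that $E = e^{a - \tau}$ and
\begin{equation} \label{ab}
a_\tau = 2N, \qquad b_\tau = 2\Gamma + 2N - X^2 - Y^2.
\end{equation}
Call a function on $\cD$ {\em tempered} if it is $O(e^{\epsilon \tau})$ for
every $\epsilon > 0$. Fix $\sigma \in (0, \min(1, 2\delta))$. The product of $E$
or $N$ with a tempered function is $O(e^{-\sigma \tau})$. We claim that
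$\partial_\theta^k (X, Y, a, b)$ is tempered for all $k$.

For $k = 0$, this follows from Lemma \ref{lem:grad} and (\ref{ab}). By Lemma
\ref{lem:grad} and (\ref{Elower}), the functions $X_\theta$, $Y_\theta$ and
$b_\theta = -4wz/E$ are tempered. Then so is $a_\theta$, since
$a_{\theta \tau} = 2N b_\theta$. Suppose that $k \ge 2$ and that the claim holds
below $k$. Write $X_k = \partial_\theta^k X$, and so on, and put
$G = 1 + |X_k| + |Y_k| + |a_k| + |b_k|$. When we differentiate (\ref{XY}) and
(\ref{ab}) $k$ times, the derivatives of order $k$ appear linearly. We obtain
\begin{align*}
e_- X_k & = \tfrac12 (Y_k - X_k) + O(e^{-\sigma \tau}) G, \qquad
e_+ Y_k = \tfrac12 (X_k - Y_k) + O(e^{-\sigma \tau}) G, \\
T a_k & = O(e^{-\sigma \tau}) G, \qquad
T b_k = - 2 X X_k - 2 Y Y_k + O(e^{-\sigma \tau}) G + \text{(tempered)}.
\end{align*}
For $\epsilon \in (0,1)$, put $F = \max(|X_k|, |Y_k|, |a_k|, \epsilon |b_k|)$.
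Then
\[
F' \le \left( C \epsilon + C_\epsilon e^{-\sigma \tau} \right) F + \text{(tempered)},
\]
where $C$ only depends on the bound for $X$ and $Y$. As $\epsilon$ is arbitrary,
this proves the claim.

It follows that all $\theta$-derivatives of $w_\tau = E z_\theta + 2Nw$, and of
$a_\tau$, are $O(e^{-\sigma \tau})$. Hence $w$ and $a$ converge smoothly on
$I_\infty$, at this rate. Integrating $\phi_\tau = w$ gives the expansion of
$\phi$ in (\ref{asympt}). Then $z = E \phi_\theta$ is $O(e^{-\sigma \tau})$,
with all of its $\theta$-derivatives, and (\ref{wz}) gives the expansion of
$\log N$. The lower bound on $X$ and $Y$ gives $w_\infty^2 > \gamma$.

It remains to locate the endpoints. By (\ref{lambdaeq}), $\log \lambda$ and
$\log \nu$ are bounded on $\cD$. By (\ref{meq}), $v_\theta$ and $-u_\theta$ lie
between positive constants. Differentiating $e_- v = 0$ gives, inductively,
$e_- \partial_\theta^k v = O(e^{-\sigma \tau}) (1 + |\partial_\theta^k v|)$.
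Hence all $\theta$-derivatives of $v$ are bounded, and $v_\tau = E v_\theta$
shows that $v$ converges smoothly on $I_\infty$. The same is true for $u$. Thus
the endpoints of the gradient lines trace out a smooth spacelike arc in the
graph $\cB$. If $\theta$ is interior to $I_\infty$ then its endpoint $p$ is
interior to $\Delta$, so $p \in \cS$ by Lemma \ref{lem:cont}. A point of $M$
near $p$ lies in $\cD$ and has large $\tau$. Since $v$ is increasing along
$\Sigma_\tau$, it lies on a gradient line close to the one through $p$.
\end{proof}

\subsection{Points of positive density} \label{subsect3.3}

\begin{proposition} \label{prop:density}
Let $\Sigma$ be a singular level arc. Suppose that $\theta_0 \in I_\infty$ has
$m_\infty(\theta_0) > 0$, and let $p$ be the endpoint of its gradient line.
Assume that $\theta_0$ is interior to $I_\infty$, or that $p$ is interior to
$\Delta$. Then $\cD$ contains a subcritical arc and $p$ is a Kasner point.
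\end{proposition}
\begin{proof}
Put $N_0(\tau) = N(\tau, \theta_0)$, which is integrable by (\ref{minfty}).
Applying Lemma \ref{lem:harnack} along the gradient line, from a point where
$N_0$ is smallest on $[\tau - 1, \tau]$, shows that $N_0(\tau) \rightarrow 0$.
Put
\begin{equation}
L = \frac{8}{m_\infty(\theta_0)}, \qquad \ell = \log (L+1), \qquad
B_\tau = \{ \theta \in I_\tau \, : \, |\theta - \theta_0| \le L e^{-\tau} \}.
\end{equation}

We first spread the bound on $N_0$ over $B_\tau$. Given $\theta \in B_\tau$,
write $\theta = \theta_0 + c L e^{-\tau}$ with $|c| \le 1$. The curve
\[
s \mapsto \left( s, \: \theta_0 + c (e^{\ell - \tau} - e^{-s}) \right),
\qquad s \in [\tau - \ell, \tau],
\]
goes from $(\tau - \ell, \theta_0)$ to $(\tau, \theta)$ in $\cD$. It is causal
by (\ref{Elower}). By Lemma \ref{lem:harnack}, for large $\tau$,
\begin{equation}
\overline{N}(\tau) = \max_{B_\tau} N \le 2 e^{4\gamma \ell} N_0(\tau - \ell).
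\end{equation}
Thus $\overline{N}$ is integrable and tends to zero.

Next, we control the light cones. Choose $\tau_1$ so that
$2 \int_{\tau_1}^\infty \overline{N} \, d\tau \le \frac14$. The $B_\tau$'s are
nested, so $m(\tau, \theta) \ge e^{-1/4} m(\tau_1, \theta)$ for
$\theta \in B_\tau$ and $\tau \ge \tau_1$. The function $m(\tau_1, \cdot)$ is
continuous, and is at least $m_\infty(\theta_0)$ at $\theta_0$. Hence there is
some $\tau_2$ so that on $\cC = \{\tau \ge \tau_2, \, \theta \in B_\tau\}$,
\begin{equation} \label{cone}
m \ge \frac12 m_\infty(\theta_0), \qquad E \le \frac{L}{4} e^{-\tau}.
\end{equation}
It follows that $\cC$ is past-closed. By (\ref{lambdaeq}), $\lambda$ and $\nu$
have positive lower bounds on $\cC$. By (\ref{meq}), $u_\theta$ and $v_\theta$
are bounded there, so the arcs $\{\tau\} \times B_\tau$ converge to $p$ in the
plane. Under either of our two assumptions, these arcs do not meet the sides
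when $\tau$ is large. Then by (\ref{cone}), each half of
$\{\tau\} \times B_\tau$ has horizon length at least four.

We now find the limiting velocity. By Lemma \ref{lem:grad}, the functions $z$,
$Dw$ and $Dz$ are $O(e^{-\tau/2})$ on $\cC$. Along the gradient line,
$(mw)_\tau = m Dz$. Hence for some $w_\infty \in \R$,
\[
mw = m_\infty(\theta_0) \, w_\infty + O(e^{-\tau/2}).
\]
In particular, $w \rightarrow w_\infty$. Since $m \ge m_\infty(\theta_0)$ on the
line, we also have the one-sided bound $w^2 \le w_\infty^2 + C e^{-\tau/2}$.
Then (\ref{wz}) gives
\begin{equation}
(\log N_0)_\tau \ge 2(\gamma - w_\infty^2) - C' e^{-\tau/2}.
\end{equation}
If $w_\infty^2 \le \gamma$ then $N_0$ has a positive lower bound, which is a
contradiction. Thus $w_\infty^2 > \gamma$.

By (\ref{Elower}), on $B_\tau$ we have
$|w - w(\tau, \theta_0)| \le L \max_{B_\tau} |Dw|$. So $X$ and $Y$ converge to
$w_\infty$, uniformly on $B_\tau$. Therefore $\{\tau\} \times B_\tau$ is
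subcritical for large $\tau$, with $\delta = \frac13 (w_\infty^2 - \gamma)$.
By Proposition \ref{prop:sub}, $p$ is a Kasner point.
\end{proof}

\begin{corollary} \label{cor:flux}
If $\Sigma$ is a singular level arc with $\cF_\infty \neq 0$ then $\cD$ contains
a subcritical arc.
\end{corollary}
\begin{proof}
By (\ref{lower}), $m_\infty$ is positive on a set of positive measure, and hence
at an interior point of $I_\infty$. Now apply Proposition \ref{prop:density}.
\end{proof}

Theorem \ref{thm:flux}, with $r_* = e^{-\tau_*/2}$, follows from Corollaries
\ref{cor:measure} and \ref{cor:flux} and Proposition \ref{prop:sub}. (If the arc
there meets $\{t = 0\}$, replace it by a later level set between the rays.)

\begin{proof}[Proof of Theorem \ref{thm:mass}]
If $p$ is a Kasner point then by (\ref{kasner}), $\varpi$ is comparable to
$r^{-\alpha^2}$ along the line. Hence (\ref{masscond}) holds.

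Conversely, suppose that (\ref{masscond}) holds. By Lemma \ref{lem:arc}, $p$ is
interior to the triangle $\Delta$ of a singular level arc. We have
$2 \varpi = \lambda \nu/\omega + r + Q^2/r$, so
$\varpi_v = R \nu \phi_v^2/\omega$ and $\varpi_u = R \lambda \phi_u^2/\omega$.
Thus $\varpi$ is nonincreasing in $r$ along the line, and
\[
\frac{1}{2 r \varpi(r)} \le \int_r^{2r} \frac{d\rho}{\rho^2 \varpi(\rho)}.
\]
Hence $r \varpi \rightarrow \infty$. Then (\ref{metric}) shows that $N$ is
asymptotic to $Q^2/(8 r \varpi)$. As $d\tau = -2 \, dr/r$, the integral of $N$
along the line is finite. The theorem now follows from Proposition
\ref{prop:density}.
\end{proof}

\section{Generic initial data} \label{sect4}

In this section we show that the limiting flux can be made nonzero by a small
perturbation, and prove Theorem \ref{thm:generic}. We do not have to control the
perturbed solution up to the singularity. It is enough that the two sides are
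left unchanged.

\begin{proposition} \label{prop:perturb}
Let $d$ be an initial data set, and let $p$ and $I$ be as in Lemma
\ref{lem:arc}. Then there are initial data $d_j$, which agree with $d$ outside
of a fixed compact set and converge smoothly to $d$, so that the development of
each $d_j$ has a singular level arc over $I$ with $\cF_\infty \neq 0$.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the arc from Lemma \ref{lem:arc}. By (\ref{gap}), the open
rectangle $\{u_2 < u < u_1, \, v_1 < v < v_2\}$ contains points of $\cD$. Choose
$s$ so that $\Sigma_s$ has a compact subarc $A$, with nonempty interior, in this
rectangle. The left side has $v < v_1$ and the right side has $u < u_2$.
So neither of them meets $J^+(A)$.

We first describe the Cauchy data on $\Sigma_s$. Keep the curve
$\theta \mapsto (u,v)$ and the value $R = e^{-s}$ fixed. Suppose that we are
given functions $m > 0$, $N > 0$, $w$ and $\phi$ of $\theta$, with
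\begin{equation} \label{momentum}
(\log N)_\theta = - 4 w \phi_\theta.
\end{equation}
Define $\lambda$ and $\nu$ by (\ref{meq}), and put
\[
\omega = \frac{2N\lambda\nu}{RW}, \qquad z = \frac{R \phi_\theta}{m}, \qquad
\phi_v = \frac{\lambda (w+z)}{R}, \qquad \phi_u = \frac{\nu (w-z)}{R}.
\]
These first derivatives of $R$ and $\phi$ are consistent with their tangential
derivatives. The first equation in (\ref{evol}) now determines all second
derivatives of $R$ on $\Sigma_s$. The constraints (\ref{Nnull}) then prescribe
$\omega_u$ and $\omega_v$. Their difference is (\ref{momentum}), so they are
consistent with the tangential derivative of $\omega$. Thus we obtain Cauchy
data that satisfy the constraints, and that depend locally and smoothly on
$(m, N, w, \phi)$.

Start with the functions $(m, N, w, \phi)$ of the given solution. Choose a
smooth function $f \not\equiv 0$, supported in the interior of $A$, with
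$\int f \phi_\theta \, d\theta = 0$. Choose a smooth function $\chi \ge 0$,
supported in the interior of $A$, that is one on the support of $f$. For small
$\epsilon$ and $\eta$, leave $\phi$ alone and put
\begin{equation}
\widetilde{w} = w + \epsilon f, \qquad
\log \widetilde{N} = \log N - 4 \epsilon \int_{\theta_-(s)}^\theta f \phi_\theta,
\qquad \widetilde{m} = (1 + \eta \chi \widetilde{w}) \, m.
\end{equation}
These functions satisfy (\ref{momentum}), and agree with the old ones off of $A$.

Extend $\Sigma_s$ to a smooth spacelike graph over $J$ that lies in $M$ and
coincides with $\{t = 0\}$ outside of a compact set. To do so, one descends from
the ends of $\Sigma_s$ along nearly null lines and smooths the corners. Put the
new data on $\Sigma_s$ and the old data on the rest of the graph. By Cauchy
stability, for small $\epsilon$ and $\eta$ we can solve backward to
$\{t = 0\}$. This gives initial data $d_{\epsilon, \eta}$. They agree with $d$
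outside of the compact set $J^-(A) \cap \{t = 0\}$, and converge smoothly to $d$
as $(\epsilon, \eta) \rightarrow 0$.

In the development of $d_{\epsilon, \eta}$, the curve $\Sigma_s$ is a level arc.
By finite speed of propagation, the solution near its two sides is the same as
before. In particular, $R$ tends to zero along them, so the arc is singular.
The right-hand side of (\ref{Fprime}) is also the same as before. Hence the new
limiting flux is
\begin{equation} \label{newflux}
\cF_\infty + \epsilon \int_A f m \, d\theta +
\eta \int_A \chi (w + \epsilon f)^2 m \, d\theta.
\end{equation}
The last integral is positive for all but at most one value of $\epsilon$. When
it is positive, (\ref{newflux}) vanishes for at most one value of $\eta$.
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For an open interval $I \subset J$ with rational endpoints, let
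$\cK_I \subset \cX$ be the set of data whose development has a subcritical arc
lying over $I$. Subcriticality is given by strict inequalities on a compact arc,
along which $dR \neq 0$. By Cauchy stability, $\cK_I$ is open. Hence its
boundary $\partial \cK_I$ is closed and nowhere dense, and
$\cX - \bigcup_I \partial \cK_I$ is residual.

Let $d$ lie in this residual set and let $p \in \cS$ be spacelike. Take any $I$
that contains $x(p)$. The triangle of a level arc over $I$ also lies over $I$.
So by Proposition \ref{prop:perturb}, Corollary \ref{cor:flux} and
admissibility, $d$ is in the closure of $\cK_I$. As $d \notin \partial \cK_I$,
we have $d \in \cK_I$. By Proposition \ref{prop:sub}, there is a Kasner point
over $I$. Since $t_{\max}$ is continuous, letting $I$ shrink to $x(p)$ gives
Kasner points that converge to $p$.
\end{proof}

The proof works for any $W$ that satisfies (\ref{Wform}), and when $J$ is a
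circle. In particular, Theorem \ref{thm:generic} holds for the spacetimes of
Example \ref{ex:models}.

\begin{example} \label{ex:spike}
We use the description of Cauchy data in the proof of Proposition
\ref{prop:perturb}, on the line $\{t = 0\}$, with $\theta = x$. Take
$R = e^{-s}$ with $s$ large, $m = 1$, $\phi = 0$ and $N = \delta/4$. Let $w$
equal $w_0$ on one interval and $-w_0$ on another, each of length $5 e^{-s}$,
where $w_0^2 > 2\gamma + 2\delta$. A slightly later level arc contains two
subcritical arcs, on which $w$ has opposite signs. This persists for nearby
data. By Proposition \ref{prop:sub}, we obtain Kasner points with
$w_\infty > 0$ and with $w_\infty < 0$. By Lemma \ref{lem:cont}, the arc of
$\cB$ between them lies in $\cS$. On the Kasner set, $w_\infty$ is continuous
and nonzero. Hence this arc contains a point that is not a Kasner point.
\end{example}

\section{Discussion}

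We showed that in the spacelike part of the singular boundary, the behavior
predicted by Belinski and Khalatnikov occurs generically on an open dense set.
The proof does not follow the bounces. It uses the monotonic energy to find
curves along which their total effect is finite, and the monotonicity of the
mass to pass from a curve to a neighborhood.

Several questions remain. One is the size of the exceptional set, and the
behavior of the solution near its points. Another is whether generic smooth data
can produce null segments in $\cS$. The perturbation in Section \ref{sect4}
needs two boundary points that are spacelike separated, so it says nothing about
this. A third is whether the genericity assumption in Theorem \ref{thm:generic}
can be dropped. By Theorem \ref{thm:flux}, a counterexample would have vanishing
limiting flux for every singular level arc near some point. Finally, one can ask
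about a charged scalar field, for which the flux that we used is no longer
conserved.

\end{document}
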